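\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\tK}{\widetilde K}
\newcommand{\uL}{\underline L}

\begin{document}

\title[Almost sure scattering and its failure]{Almost sure scattering and its failure for nonlinear wave equations of power-type on $\bR^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing wave equation of power $3\le\rho\le5$ on $\bR^3$ for large, non-radial, spatially decaying data randomized on unit cubes in frequency. We prove almost sure scattering for all such $\rho$ at regularity $s>\frac12$, and for the cubic equation at regularity $s>\frac16$. We also show that almost sure scattering is false for $s<\frac1{2\rho}$. Thus the cubic equation, which is almost surely globally well-posed for every $s>0$, has scattering threshold exactly $\frac16$.
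\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behavior of real-valued solutions to
\begin{equation}\label{nlw}
\left\{\begin{aligned}
&\Box u+F(u)=0\ \text{ on }\bR\times\bR^3,\qquad F(u)=|u|^{\rho-1}u,\\
&(u,u_t)|_{t=0}=(f_1,f_2)\in\cH^s:=H^s(\bR^3)\times H^{s-1}(\bR^3),
\end{aligned}\right.
\end{equation}
where $\Box=\partial_t^2-\Delta$ and $3\le\rho\le5$. We prove that solutions with large, spatially decaying random data scatter almost surely, for every such $\rho$ and at super-critical regularities. We also find an obstruction to scattering at low regularity. For $\rho=3$ the two results match.

\medskip

The problem \eqref{nlw} is locally well-posed for $s\ge s_c=\frac32-\frac2{\rho-1}$ \cite{LS} and ill-posed below this exponent \cite{CCT}. Following Bourgain \cite{B96} and Burq and Tzvetkov \cite{BT1}, one can go below $s_c$ by randomizing the data. L\"uhrmann and Mendelson \cite{LM1} used a unit-scale frequency decomposition for this purpose and obtained global solutions for $\rho<5$. Almost sure global well-posedness on $\bR^3$ was then established for $s>0$ if $\rho=3$ (by the method of \cite{BT2}, see \cite{LM1}), for $s>\frac{\rho-1}{\rho+1}$ if $3<\rho<5$ \cite{LM2}, and for $s>\frac12$ if $\rho=5$ by Oh and Pocovnicu \cite{OP}. On the torus, Sun and Xia \cite{SX} reached $s>\frac{\rho-3}{\rho-1}$. Each of \cite{LM1,LM2,OP} leaves open whether the large solutions scatter.

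\medskip

The published results on this question use symmetry or other randomizations. De Suzzoni \cite{S1,S2} randomizes after the Penrose transform, and treats radial data for $3\le\rho<4$ and non-radial data for $\rho=3$. Bringmann \cite{Br1} treats $\rho=5$ and $s>0$ with a radial randomization. For the energy-critical equation on $\bR^4$, Dodson, L\"uhrmann and Mendelson \cite{DLM1,DLM2} randomize radial functions and reach $s>0$. Bringmann \cite{Br2} and Spitz \cite{Sp} remove the symmetry there, for $s>\frac{11}{12}$ and $s>\frac56$ respectively, by randomizing in further variables.

\medskip

We use the real-valued form \cite{LM2,OP} of the randomization in \cite{LM1}. Fix an even $0\le\psi\in C_c^\infty((-1,1)^3)$, equal to $1$ near the origin, with $\sum_{k\in\mathbb Z^3}\psi(\xi-k)=1$. Let $P_k=\psi(D-k)$. Let $h_k,l_k$ be complex random variables with $h_{-k}=\overline{h_k}$ and $l_{-k}=\overline{l_k}$. Apart from this relation, their real and imaginary parts $X$ are independent, with $\mathbb Ee^{\gamma X}\le e^{c\gamma^2}$ for all $\gamma\in\bR$. For real-valued $f=(f_1,f_2)$ set
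\[
f^\omega=\Bigl(\sum_kh_k(\omega)P_kf_1,\ \sum_kl_k(\omega)P_kf_2\Bigr),
\]
and let $u_f^\omega$ be the free wave with data $f^\omega$. For $s\ge0$, almost surely there is a unique maximal solution $u=u_f^\omega+v$ of \eqref{nlw} with data $f^\omega$ such that $\vec v=(v,v_t)\in C_t\cH^1$ and $v\in L^4_{t,loc}L^{12}_x$. We call it \emph{the solution}. Finally, let
\[
\cH^{s,m}=\{f:\ x^\gamma f\in\cH^s\text{ for all }|\gamma|\le m\}.
\]

\begin{theorem}\label{thm:all}
Let $3\le\rho\le5$, $s>\frac12$ and $f\in\cH^{s,2}$. For almost every $\omega$ the solution $u$ is global, and there are free waves $v_\pm$ with data in $\cH^1$ such that
\[
\|\vec u(t)-\vec u_f^{\,\omega}(t)-\vec v_\pm(t)\|_{\cH^1}\longrightarrow0\quad\text{as }t\to\pm\infty.
\]
\end{theorem}

This covers the whole range of regularities in the global existence theorems of \cite{LM1,LM2,OP}, including the energy-critical case. It contains super-critical regularities for every $\rho>3$. For the cubic equation we can go much lower.

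\begin{theorem}\label{thm:cubic}
There is an absolute constant $m$ with the following property. Let $\rho=3$, $s>\frac16$ and $f\in\cH^{s,m}$. For almost every $\omega$ the solution $u$ is global, and there are free waves $v_\pm$ with data in $\cH^{1/2}$ such that
\[
\|\vec u(t)-\vec u_f^{\,\omega}(t)-\vec v_\pm(t)\|_{\cH^{1/2}}\longrightarrow0\quad\text{as }t\to\pm\infty.
\]
\end{theorem}

In particular, $u$ scatters in $\cH^s$ for $\frac16<s\le\frac12$. In view of \cite{Br1,DLM2}, one might expect scattering for all $s>0$. This is false, even in the weakest of these topologies.

\begin{theorem}\label{thm:fail}
Let $3\le\rho\le5$ and let the $h_k$ be standard Gaussians. There is an $f$, belonging to $\cH^{s,m}$ for all $s<\frac1{2\rho}$ and all $m$, for which the following holds almost surely. If the solution $u$ exists for all $t\ge0$, which is the case for $\rho=3$, then there is no free wave $u_+$ with data in $\cH^0$ such that $\|\vec u(t)-\vec u_+(t)\|_{\cH^0}\to0$ as $t\to\infty$.
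\end{theorem}

The proof of Theorem~\ref{thm:all} uses the conformal energy, as in the deterministic theory \cite{St,GV}. We place the full solution in the potential term, as was done for the usual energy in \cite{LM2}. The only error term is then $\int F(u)\tK u_f^\omega$, where $\tK$ is the conformal multiplier. Since $\tK$ is a symmetry of the linear equation, $\tK u^\omega_f$ is again a random free wave. The error can therefore be estimated by the interpolation of \cite{OP,SX}, now with a decaying potential energy.

The exponent $\frac1{2\rho}$ comes from wave packets, whose role in this problem was pointed out in \cite{Br2}. A packet of unit size and frequency $N$ keeps its amplitude $N^{-s}$ for a time $N$. Along its path $F(u)$ may have a non-zero mean, an effect known in optics as rectification \cite{JMR}. This mean radiates a wave of frequency one and $L^2$ norm $N^{1/2-\rho s}$, which leads to Theorem~\ref{thm:fail}. For Theorem~\ref{thm:cubic} we first construct this radiation pointwise, using the positivity of the fundamental solution as in John \cite{J}. We then control the remainder by the conformal energy with a ghost weight \cite{A}. Flux estimates were first applied to random data in \cite{Br1}.

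\begin{remark}
No symmetry or smallness is assumed in Theorems~\ref{thm:all} and~\ref{thm:cubic}, but our proofs do need the spatial decay of $f$. We do not settle the problem for general $f\in\cH^s$, except in the negative sense of Theorem~\ref{thm:fail}. The endpoint $s=\frac16$ for $\rho=3$ and the range $\frac1{2\rho}\le s\le\frac12$ for $\rho>3$ are not treated.
\end{remark}

\noindent{\it Notation:} By time reversal we only consider $t\ge0$. We write $\|\cdot\|_q$ for the norm of $L^q(\bR^3)$, and $\Box^{-1}$ for the forward solution operator with zero data. We put $r=|x|$, $\theta=x/r$ and $t_\pm=t\pm r$. The letters $M,N$ denote dyadic frequencies.

\medskip

\noindent{\it Organization of the paper:} Section~\ref{sec:pre} contains the preliminaries and Section~\ref{sec:avg} the estimates for $u_f^\omega$. The three theorems are proved in Sections~\ref{sec:all}, \ref{sec:cubic} and~\ref{sec:fail}.

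\section{Deterministic and probabilistic preliminaries}\label{sec:pre}

\subsection{Deterministic preliminaries}

We use the following form of the Strichartz estimates.

\begin{proposition}[\cite{LS,KT}]
If $\frac1q+\frac1p\le\frac12$, $p<\infty$ and $\frac1q+\frac3p=\frac32-\gamma$, then free waves satisfy $\|\phi\|_{L^q_tL^p_x}\lesssim\|\vec\phi(0)\|_{\dot H^\gamma\times\dot H^{\gamma-1}}$.
\end{proposition}

These give the usual local theory for $\Box v+F(z+v)=0$ with $z\in L^\rho_{t,loc}L^{2\rho}_x$ and data in $\cH^1$; see \cite{LM2,OP}. There is a unique maximal solution with $\vec v\in C_t\cH^1$ and $v\in L^4_{t,loc}L^{12}_x$. On compact subintervals of its lifespan it is stable under small changes of $z$ in $L^\rho_tL^{2\rho}_x$. If $\rho<5$, it continues as long as its $\cH^1$ norm stays bounded.

Let $L=\partial_t+\partial_r$, $\uL=\partial_t-\partial_r$, $\kappa=1+t^2+r^2$ and
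\[
K=\kappa\partial_t+2t\,x\cdot\nabla=\tfrac12\jb{t_+}^2L+\tfrac12\jb{t_-}^2\uL,\qquad\tK=K+2t.
\]
Then $\tK v=r^{-1}K(rv)$, and $\tK$ maps free waves to free waves. The space-time divergence of $K$ is $8t$, so
\begin{equation}\label{ibp}
\int_0^{t_1}\!\!\int b\,Ka=\Bigl[\int\kappa ab\,dx\Bigr]_0^{t_1}-\int_0^{t_1}\!\!\int a\,(K+8t)b.
\end{equation}
The conformal energy is $Q[v](t)=\int e[v]\,dx$, where
\[
e[v]=\frac{\jb{t_+}^2|L(rv)|^2+\jb{t_-}^2|\uL(rv)|^2}{4r^2}+\frac{\kappa|\nabla_\theta v|^2}{2r^2}.
\]
The next lemma is classical; compare \cite{GV}.

\begin{lemma}\label{lem:conf}
{\rm(i)} For every $q<\infty$,
\[
\|\vec v(t)\|_{\cH^1}+\|v(t)\|_{L^2(r^2dr;L^q_\theta)}+\jb t^{2/3}\|v(t)\|_6\lesssim_q Q[v](t)^{1/2}.
\]
{\rm(ii)} Let $\mu=\mu(t_-)>0$ be smooth and non-increasing, with $\mu,\mu'$ bounded. Then
\begin{align}
\frac d{dt}\int\mu\,e[v]&\le\int\mu\,\tK v\,\Box v-\frac12\int|\mu'|\jb{t_+}^2\frac{|L(rv)|^2}{r^2},\label{kin}\\
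\frac d{dt}\int\mu\kappa\frac{|u|^{\rho+1}}{\rho+1}&\le\int\mu\,F(u)\tK u.\label{pot}
\end{align}
\end{lemma}

\begin{proof}
Let $\phi=rv$. Integration by parts in $r$ gives $\|\phi\|_{L^2(drd\theta)}\le2\|t_-\phi_r\|_{L^2(drd\theta)}$, so $\|v\|_2^2\lesssim Q$. The first two bounds in (i) follow, the second by Sobolev's inequality on $S^2$.

Let $X=\iint\phi^6drd\theta=\int r^4v^6dx$. On $S^2$ we have $\|\phi\|_{L^6}^6\lesssim\|\phi\|_{L^4}^4\|\phi\|_{H^1}^2$, and $\sup_r\|\phi\|_{L^4_\theta}^4\lesssim Q^{1/2}X^{1/2}$. Hence $X\lesssim Q^3$, which gives the $L^6$ bound for $r\gtrsim t$. For $t\ge1$ and a cutoff $\chi$ to $r\le t/2$ we have $\|\nabla(\chi v)\|_2^2\lesssim Q/t^2$, and Sobolev's inequality completes (i).

A direct computation gives $r^2\tK v\,\Box v=LA+\uL B+\operatorname{div}_\theta(\cdots)$, where
\[
4A=\jb{t_-}^2|\uL\phi|^2+\jb{t_+}^2|\nabla_\theta v|^2,\qquad4B=\jb{t_+}^2|L\phi|^2+\jb{t_-}^2|\nabla_\theta v|^2.
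\]
Here $A+B=r^2e[v]$, and $A=B$ at $r=0$. Since $L\mu=0$ and $\uL\mu=2\mu'$, we obtain \eqref{kin}. Finally, $(\rho+1)F(u)\tK u=(K+2(\rho+1)t)|u|^{\rho+1}$. So \eqref{pot} follows from \eqref{ibp}, $\rho\ge3$ and $K\mu=\jb{t_-}^2\mu'\le0$.
\end{proof}

By approximation, (ii) holds in integrated form if $v$, $u$, $\jb x\nabla_{t,x}v$, $\jb x\nabla_{t,x}u$ are in $C_tL^2_x$ and $\jb x\Box v$, $\jb xF(u)$ are in $L^1_{t,loc}L^2_x$. Such weighted bounds propagate from $t=0$ for $\cH^1$ solutions of $\Box v=Vv$ with $V\in L^1_{t,loc}L^3_x$. To see this, apply the energy inequality and Gronwall's lemma to $\jb x(1+\jb x/R)^{-1}v$ and let $R\to\infty$. This covers every use of (ii) below.

\begin{lemma}\label{lem:packet}
There is an absolute constant $n$ such that the following holds. Let $|k|\sim N$, $|k|\ge16$, and let $g$ be supported in $k+(-2,2)^3$ with $\|g\|_{C^n}\le A$. Put $\tau=1+t/N$ and $\mathbf e=\pm k/|k|$. Then $I=\int e^{i(x\cdot\xi\mp t|\xi|)}g(\xi)\,d\xi$ satisfies
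\[
|I(t,x)|\lesssim A\,\tau^{-1}\bigl(1+|x-t\mathbf e|/\tau\bigr)^{-2}\jb{t_-}^{-10}.
\]
\end{lemma}

\begin{proof}
With $\xi=k+\eta$ the phase is, up to a constant, $(x-t\mathbf e)\cdot\eta\mp\frac tN\Phi(\eta)$, where $\Phi(\eta)=N(|k+\eta|-|k|-\eta\cdot k/|k|)$. All derivatives of $\Phi$ are bounded, and $\Phi$ is uniformly convex in the two directions orthogonal to $k$. We use stationary phase in these directions if $|x-t\mathbf e|\lesssim\tau$, and integrate by parts otherwise. This gives the bound without its last factor.

Next write $I=\partial_t^{10}\phi$, and recall that $\jb{t_-}^{10}|\partial_t^{10}\phi|\lesssim\sum_{|\gamma|\le10}|\Gamma^\gamma\phi|$, where $\Gamma$ runs over the generators of translations, rotations, boosts and scaling \cite[Chapter II]{So}. Each $\Gamma^\gamma\phi$ has the same form as $I$, with a symbol of size $O(A)$ in $C^{n-10}$. The first step applies to it.
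\end{proof}

\subsection{Probabilistic preliminaries}

By \cite[Lemma 3.1]{BT1}, for $2\le p<\infty$,
\begin{equation}\label{khin}
\Bigl\|\sum_k(c_kh_k+c_k'l_k)\Bigr\|_{L^p_\omega}\lesssim_p\Bigl(\sum_k|c_k|^2+|c_k'|^2\Bigr)^{1/2}.
\end{equation}
We combine this with Minkowski's inequality and with the unit-scale Bernstein inequality \cite{LM1}. The latter says that $\|g\|_q\lesssim\|g\|_p$ for $p\le q$ if $\hat g$ is supported in a cube of bounded size.

\section{Averaging effects for the randomized initial data}\label{sec:avg}

Write $u_f^\omega=\sum_{N\ge16}z_N$. Here $z_{16}$ collects the terms with $|k|\le16$, and $z_N$ collects those with $N/2<|k|\le N$ for $N\ge32$. For $f\in\cH^{s,m}$ the numbers
\[
A_k=\|\jb x^mP_kf_1\|_2+\jb k^{-1}\|\jb x^mP_kf_2\|_2
\]
satisfy $\sum\jb k^{2s}A_k^2<\infty$. Let $\phi_k$ denote the free wave with data $(P_kf_1,0)$ or $(0,P_kf_2)$. The free wave $\tK\phi_k$ has data
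\begin{equation}\label{Kdata}
\bigl(\jb x^2\partial_t\phi_k,\ \jb x^2\Delta\phi_k+2x\cdot\nabla\phi_k+2\phi_k\bigr)\big|_{t=0}.
\end{equation}
So its frequencies lie in the same cube, and for $m\ge2$ its data have size $O(\jb kA_k)$ in $\cH^0$.

\begin{lemma}\label{lem:avg1}
Let $s>\frac12$ and $f\in\cH^{s,2}$. Set
\[
g(t)=\sum_NN^{1/2}\|z_N(t)\|_{(\rho+1)/2},\qquad G(t)=\sum_{N\ge32}N^{-1/2}\|\tK z_N(t)\|_\infty.
\]
Almost surely, $\int_0^\infty\jb t^{-1}(1+g)G\,dt<\infty$ and
\[
\sum_N\Bigl(\|z_N\|_{L^\rho_tL^{2\rho}_x}+\|z_N\|_{L^\rho_tL^{6\rho/5}_x}+\|\jb x^2z_N(0)\|_{\rho+1}\Bigr)<\infty.
\]
\end{lemma}

\begin{proof}
We have $\|P_kf_j\|_1\lesssim\|\jb x^2P_kf_j\|_2$. Estimating the convolution kernel by Lemma~\ref{lem:packet}, or by Kirchhoff's formula when $|k|\le16$, gives $\|\phi_k(t)\|_\infty\lesssim A_k(1+t/\jb k)^{-1}$. Also $\|\phi_k(t)\|_2\lesssim A_k$; near frequency zero this uses $L^1\cap L^2\subset\dot H^{-1}$. By \eqref{khin}, for $2\le q\le p<\infty$,
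\[
\|z_N(t)\|_{L^p_\omega L^q_x}\lesssim N^{-s}(1+t/N)^{-(1-2/q)}.
\]
For $q=2\rho$ and $q=6\rho/5$ we have $\rho(1-2/q)>1$. So the $L^\rho_t$ norm of the right side is $O(N^{1/\rho-s})$, which is summable. Similarly $\|\jb x^2z_N(0)\|_{L^p_\omega L^{\rho+1}_x}\lesssim N^{-s}$, and $\|g(t)\|_{L^2_\omega}\lesssim1$ uniformly in $t$.

For $q\ge4$ and $|k|>16$, the Strichartz estimate with $\gamma=2/q$ and the unit-scale Bernstein inequality give $\|\tK\phi_k\|_{L^q_{t,x}}\lesssim\jb k^{1+2/q}A_k$. By \eqref{khin} and the usual Bernstein inequality,
\[
\|\tK z_N\|_{L^q_{\omega,t}L^\infty_x}\lesssim N^{1-s+5/q}.
\]
Thus $G\in L^q_{\omega,t}$ for large $q$. By H\"older's inequality in $\omega$ and then in $t$, the integral in the statement has finite expectation.
\end{proof}

Theorem~\ref{thm:cubic} requires finer information. For dyadic $1\le U\le T$ define the \emph{block}
\[
\Omega_{T,U}=\{(t,r)\in[0,\infty)^2:\ T\le\jb{t_+}<2T,\ U\le\jb{t_-}<2U\},
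\]
which we also regard as a subset of space-time. On a given block put
\[
g^*(\theta)=\operatorname*{ess\,sup}_{(t,r)\in\Omega_{T,U}}|g(t,r\theta)|,\qquad[g]_q=[g]_{q,T,U}=T^{2/q}\|g^*\|_{L^q(S^2)}.
\]
These quantities obey H\"older's inequality. For $N\ge32$, let $z_N'$ be the free wave with frequencies of size $N$ such that
\begin{equation}\label{zprime}
\partial_tz_N'=\tK z_N.
\end{equation}

\begin{lemma}\label{lem:avg2}
Let $f\in\cH^{s,m}$ with $m=n+5$, and let $\eps>0$. Let $\zeta_N$ be any of $z_N$, $z_N'$, $N^{-1}\partial_tz_N$, $N^{-1}\partial_tz_N'$. Almost surely, for all $N\ge32$, all blocks and all $2\le q\le\infty$,
\begin{equation}\label{zN}
[\zeta_N]_q\le C_\omega(NT)^\eps N^{-s}\min(1,N/T)^{1-2/q}\,U^{-9}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Kdata} and Sobolev's inequality in $\xi$, both $\zeta_N$ and $N^{-1}\nabla_{t,x}\zeta_N$ are random sums over $|k|\sim N$ of waves $I_k$ as in Lemma~\ref{lem:packet}, with $A\lesssim A_k$. If $U\ll T$, then $t\sim r\sim T$ and $|x-t\mathbf e|\gtrsim T|\theta-\mathbf e|$. If $U\sim T$, then $|I_k|\lesssim A_kT^{-10}$. In both cases
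\[
[I_k]_2\lesssim A_kU^{-9},\qquad[I_k]_\infty\lesssim A_k\min(1,N/T)U^{-9},
\]
and the same holds on a unit neighborhood of the block.

Fix $\theta$ and cover $\Omega_{T,U}$ by $O((NT)^2)$ squares of side $1/N$. Sobolev's inequality on each square and \eqref{khin} give, for $p>4$,
\[
\|\zeta_N^*(\theta)\|_{L^p_\omega}\lesssim(NT)^{2/p}\Bigl(\sum_kI_k^*(\theta)^2\Bigr)^{1/2}.
\]
By Minkowski's inequality, $\|[\zeta_N]_2\|_{L^p_\omega}\lesssim(NT)^{2/p}N^{-s}U^{-9}$. The same argument with cubes in $\bR^{1+3}$ bounds $[\zeta_N]_\infty$, with the loss $(NT)^{4/p}$. Take $p>4/\eps$ and sum the $p$-th moments over $N,T,U$. This proves \eqref{zN} for $q=2,\infty$, and interpolation gives the other cases.
\end{proof}

\section{Proof of Theorem \ref{thm:all}}\label{sec:all}

Fix $\omega$ as in Lemma~\ref{lem:avg1}. We may also assume that $u$ is global if $\rho=5$, by the main theorem of \cite{OP}. The theorem will follow from an a priori bound.

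\begin{proposition}\label{prop:apriori}
The solution $u=u_f^\omega+v$ is global, and
\[
\sup_{t\ge0}\bigl(\|\vec v(t)\|_{\cH^1}+\jb t^{2/3}\|v(t)\|_6\bigr)<\infty.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:all}]
We have $|F(u)|\lesssim|u_f^\omega|^\rho+|v|^3+|v|^5$. By Lemma~\ref{lem:avg1} and Proposition~\ref{prop:apriori}, the first two terms lie in $L^1_tL^2_x$. On an interval $[t_0,t_1]$ the Strichartz estimate therefore gives
\[
\|v\|_{L^4_tL^{12}_x}\le C_\omega+C_\omega\jb{t_0}^{-2/3}\|v\|_{L^4_tL^{12}_x}^4.
\]
For large $t_0$, continuity in $t_1$ shows that $v\in L^4_tL^{12}_x$ globally. Hence $F(u)\in L^1_tL^2_x$.

By interpolation, $\|v(t)\|_{6\rho/5}^\rho\lesssim\jb t^{5/3-\rho}$. With Lemma~\ref{lem:avg1} this gives $F(u)\in L^1_tL^{6/5}_x\subset L^1_t\dot H^{-1}_x$. So the Duhamel integral converges in both $\dot H^1\times L^2$ and $L^2\times\dot H^{-1}$. The free flow is unitary on these spaces, and the theorem follows.
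\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
By the local theory it suffices to prove the bound with $u_f^\omega$ replaced by $z=\sum_{N\le N_1}z_N$, uniformly in $N_1$. Now $u=z+v$ has finite conformal energy. Set
\[
E(t)=1+Q[v](t)+\int\kappa\frac{|u|^{\rho+1}}{\rho+1}\,dx.
\]
By Lemma~\ref{lem:avg1}, $E(0)\le C_\omega$. Adding \eqref{kin} and \eqref{pot} with $\mu=1$ gives
\begin{equation}\label{Eprime}
E'(t)\le\int F(u)(\tK u-\tK v)\,dx=\sum_{N\le N_1}\int F(u)\,\tK z_N\,dx.
\end{equation}
Moreover $P:=\|u\|_{\rho+1}^{\rho+1}\lesssim\jb t^{-2}E$.

The wave $\tK z_{16}$ is $O(\jb t)$ in $L^2$ and $O(1)$ in $L^6$. So it is $O(\jb t^{1/4})$ in $L^{\rho+1}$, and it contributes at most $C_\omega P^{\rho/(\rho+1)}\jb t^{1/4}\lesssim C_\omega\jb t^{-5/4}E$.

For the other terms let $\delta_hu=u(\cdot+h)-u$, $W=|u|+|u(\cdot+h)|$ and $\nu=\frac2{\rho-1}\in[\frac12,1]$. Then
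\[
|\delta_hF(u)|\lesssim\min\bigl(|\delta_hv|+|\delta_hz|,W\bigr)W^{\rho-1}\le|\delta_hv|^\nu W^{\rho-\nu}+|\delta_hz|\,W^{\rho-1}.
\]
Note that $\frac\nu2+\frac{\rho-\nu}{\rho+1}=1$ and $\|\delta_hz\|_{(\rho+1)/2}\lesssim|h|^{1/2}g(t)$. H\"older's inequality yields
\[
\|\delta_hF(u)\|_1\lesssim|h|^\nu E^{\nu/2}P^{1-\nu/2}+|h|^{1/2}g\,P^{\frac{\rho-1}{\rho+1}}\lesssim(|h|^\nu+|h|^{1/2})(1+g)\jb t^{-1}E.
\]
So the part of $F(u)$ at frequencies of size $N\ge32$ has $L^1$ norm $O(N^{-1/2}(1+g)\jb t^{-1}E)$. Inserting these bounds in \eqref{Eprime} gives
\[
E'\lesssim\bigl(C_\omega\jb t^{-5/4}+\jb t^{-1}(1+g)G\bigr)E.
\]
The coefficient is integrable by Lemma~\ref{lem:avg1}, so $E$ is bounded. Lemma~\ref{lem:conf}(i) completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:cubic}}\label{sec:cubic}

We may assume $\frac16<s<\frac15$. Fix $\sigma\in(\frac16,s)$. Below, $\eps>0$ is sufficiently small depending on $s$ and $\sigma$, and $p=2/(1-\eps)$. Fix $\omega$ as in Lemma~\ref{lem:avg2}. Implicit constants may depend on $\omega$, but not on the large dyadic number $N_0$.

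Let $z=\sum_{N>N_0}z_N$ and $\delta=N_0^{-\eps}$. Summing \eqref{zN} gives
\begin{equation}\label{zsum}
[z]_p\lesssim\delta T^\eps U^{-9},\qquad[z]_q\lesssim\delta T^{-\sigma}U^{-9}\quad(3\le q\le\infty).
\end{equation}
The following lemma solves the equation for this high frequency part. We prove it at the end of the section.

\begin{lemma}\label{lem:w}
For large $N_0$ there is a $y$ such that $w=z+y$ satisfies $y=-\Box^{-1}w^3$ and
\begin{equation}\label{y}
[y]_q\lesssim_q\delta\,T^{\frac1q-3\sigma}U^{\frac1q-1}\quad(3\le q<\infty),\qquad[y]_\infty\lesssim\delta\,T^{-\frac12-\eta}U^{-\frac34},
\end{equation}
where $\eta>0$ depends only on $\sigma$.
\end{lemma}

Since $\sigma>\frac16$, it follows that
\begin{equation}\label{w}
[w]_q\lesssim_q\delta\,T^{-\sigma}U^{-1/2}\qquad(3\le q<\infty).
\end{equation}
In particular $w\in L^\infty_tL^6_x$, so $\vec y\in C_t\cH^1$. Hence the solution is $u=w+v$, where
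\[
\Box v+v^3=-3v^2w-3vw^2
\]
and $v$ has the data of $\sum_{N\le N_0}z_N$. These data have finite conformal energy.

\begin{proposition}\label{prop:cubic}
For large $N_0$, the function $v$ is global and
\[
\sup_{t\ge0}\Bigl(Q[v](t)+\int\kappa v^4dx\Bigr)<\infty.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:cubic}]
It suffices to show that the Duhamel integral of $u^3$ converges in $\dot H^{1/2}\times\dot H^{-1/2}$ and in $L^2\times\dot H^{-1}$. By duality we must show that $\int_{t_0}^\infty\int(|v|^3+|w|^3)|\phi|\to0$ as $t_0\to\infty$, uniformly over free waves $\phi$ with data in the unit ball of $\dot H^{1/2}\times\dot H^{-1/2}$, respectively $\dot H^1\times L^2$.

In the first case, $v$ and $\phi$ lie in $L^4_{t,x}$, which handles $|v|^3$. For $|w|^3$ we use the trace estimate
\[
\iint|\phi(t,r\theta)|^2\,dr\,dt\lesssim1\qquad\text{for each }\theta.
\]
To prove it, take $\theta=e_1$ and $\phi=e^{\pm it|\nabla|}g$. In the coordinates $(|\xi|,\xi_1,\vartheta)$, with $\vartheta$ the azimuthal angle, $d\xi=|\xi|\,d|\xi|\,d\xi_1d\vartheta$. Plancherel's theorem in $(t,x_1)$ and the Cauchy--Schwarz inequality in $\vartheta$ bound the left side by $C\int|\hat g|^2|\xi|\,d\xi$. Consequently
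\[
\iint_{\Omega_{T,U}}|w|^3|\phi|\lesssim(TU)^{1/2}[w]_3^3\lesssim T^{\frac12-3\sigma}U^{-1},
\]
which is summable over the blocks.

In the second case, $\phi\in L^q_tL^\ell_x$ for $q>2$ close to $2$ and $\frac1q+\frac3\ell=\frac12$. By \eqref{w}, $\|w^3(t)\|_{\ell'}\lesssim\jb t^{-3\sigma}$. By Lemma~\ref{lem:conf}(i) and interpolation, $\|v^3(t)\|_{\ell'}\lesssim\jb t^{-1}$. Both are in $L^{q'}_t$, because $3\sigma>\frac12$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cubic}]
Choose $1\le\mu(t_-)\le2$ with $\mu'=-c\jb{t_-}^{-5/4}$. For $t_1$ in the lifespan of $v$, set
\[
\cQ=\sup_{t\le t_1}\Bigl(Q[v]+\int\kappa v^4\Bigr)+\int_0^{t_1}\!\!\int\jb{t_-}^{-5/4}\jb{t_+}^2\frac{|L(rv)|^2}{r^2}.
\]
Lemma~\ref{lem:conf}(ii) shows that $\cQ$ is finite and that
\[
\cQ\le C(N_0)+C\sup_{t_2\le t_1}\Bigl|\int_0^{t_2}\!\!\int\mu\,\tK v\,(v^2w+vw^2)\Bigr|.
\]
We claim that the last integral is $O(N_0^{-\eps}\cQ)$. For large $N_0$ this gives $\cQ\le2C(N_0)$, and the proposition follows.

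On a time slice of $\Omega_{T,U}$ we have $\kappa\sim T^2$. Using Lemma~\ref{lem:conf}(i) and H\"older's inequality on $S^2$, on such a slice
\begin{equation}\label{slice}
\|v_t\|_2\lesssim\cQ^{\frac12},\qquad\|v^2\|_2\lesssim T^{-1}\cQ^{\frac12},\qquad\|vg\|_2\lesssim T^{\eps-1}[g]_p\,\cQ^{\frac12}.
\end{equation}
Next, $2r\tK v=\jb{t_+}^2L(rv)+\jb{t_-}^2\uL(rv)$. The space-time term in $\cQ$ controls the first summand and $Q[v]$ controls the second. This gives
\[
\|\tK v\|_{L^2(\Omega_{T,U})}\lesssim(TU^{5/8}+UT^{1/2})\cQ^{1/2}\lesssim TU^{5/8}\cQ^{1/2}.
\]
Together with \eqref{slice} we obtain
\begin{align}
\iint_{\Omega_{T,U}}|\tK v\,v^2g|&\lesssim T^{\frac12}U^{\frac58}[g]_\infty\cQ,\label{D1}\\
\iint_{\Omega_{T,U}}|\tK v\,vg|&\lesssim T^{\frac12+\eps}U^{\frac58}[g]_p\cQ.\label{D2}
\end{align}
We now expand $w=z+y$ and treat three kinds of terms. Let $\gamma$ be a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

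\medskip

\noindent{\bf Terms containing $y$.} By \eqref{zsum} and \eqref{y},
\[
[y^2]_p\lesssim\delta T^{\frac12-6\sigma}U^{-\frac32},\qquad[zy]_p\lesssim\delta T^{\eps-\frac12-\eta}U^{-9}.
\]
Apply \eqref{D1} with $g=y$, and \eqref{D2} with $g=y^2+2zy$. The results are summable over the blocks, with total $O(\delta\cQ)$.

\medskip

\noindent{\bf The terms $v^2z_N$.} On $t\ge N^2$ we use \eqref{D1} and \eqref{zN}, which give
\[
\cQ\sum_{T\gtrsim N^2}T^{\frac12}(NT)^\eps N^{1-s}T^{-1}\lesssim N^{-s+3\eps}\cQ.
\]
It remains to treat the integral with weight $B=\mu\gamma(t/N^2)$ in place of $\mu$. We have $3v^2\tK v=(K+6t)v^3$. Use \eqref{ibp} and \eqref{zprime}, and then integrate by parts in $t$:
\begin{multline*}
3\iint Bz_Nv^2\tK v=\Bigl[\int Bv^3(\kappa z_N-z_N')\Bigr]_0^{t_2}\\
+\iint\bigl(v^3(z_N'\partial_tB-z_NKB)+3Bv^2v_tz_N'\bigr).
\end{multline*}
Since $T\lesssim\jb tU$ on $\Omega_{T,U}$, we have $|\partial_tB|\lesssim1$ and $|KB|\lesssim TU$. On each slice, \eqref{slice} gives
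\[
\int|v^3g|\lesssim T^{\eps-2}[g]_p\cQ,\qquad\int|v^2v_tg|\lesssim T^{-1}[g]_\infty\cQ.
\]
Integration in time costs a factor $T$. So each block contributes $O((NT)^{C\eps}N^{-s}U^{-8}\cQ)$. Only blocks with $T\lesssim N^2U$ meet the support of $B$. The total is therefore $O(N^{-s+C\eps}\cQ)$, and we sum over $N>N_0$.

\medskip

\noindent{\bf The terms $vz_Mz_N$, $N_0<M\le N$.} By \eqref{zN},
\[
[z_Mz_N]_p\le[z_M]_\infty[z_N]_p\lesssim(NT)^{2\eps}(MN)^{-s}\min(1,M/T)U^{-18}.
\]
On $t\le2M^{2/3}$, where $T\lesssim M^{2/3}U$, and on $t\ge M^2$, estimate \eqref{D2} gives a total of
\begin{equation}\label{MN}
O\bigl(M^{\frac13-s}N^{-s+C\eps}\cQ\bigr).
\end{equation}
It remains to treat the weight $B=\mu\gamma(t/M^2)(1-\gamma(t/M^{2/3}))$. Again $|\partial_tB|\lesssim1$ and $|KB|\lesssim TU$, and now $M^{2/3}\lesssim T\lesssim M^2U$ on the support. We have
\[
2v\tK v=(K+4t)v^2,\qquad(K+4t)(z_Mz_N)=z_N\partial_tz_M'+z_M\partial_tz_N'.
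\]
Use \eqref{ibp}, and then move the time derivative off the factor $z_N'$ of highest frequency:
\begin{align*}
2\iint Bz_Mz_Nv\tK v={}&\Bigl[\int Bv^2z_M(\kappa z_N-z_N')\Bigr]_0^{t_2}+\iint v^2z_M(z_N'\partial_tB-z_NKB)\\
&+2\iint Bvv_tz_Mz_N'+\iint Bv^2(z_N'\partial_tz_M-z_N\partial_tz_M').
\end{align*}
On each slice, \eqref{slice} gives
\[
\int v^2|g\tilde g|\lesssim T^{2\eps-2}[g]_p[\tilde g]_p\cQ,\qquad\int|vv_tg\tilde g|\lesssim T^{\eps-1}[g]_p[\tilde g]_\infty\cQ.
\]
So on each block the first three terms are $O((NT)^{C\eps}(MN)^{-s}U^{-17}\cQ)$. The last term obeys the same bound with an extra factor $M/T\lesssim M^{1/3}$. The total is again \eqref{MN}.

Since $s>\frac16$, the sum of \eqref{MN} over $N_0<M\le N$ is $O(N_0^{-\eps}\cQ)$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:w}]
We first prove a linear estimate. For $q_1<\infty$ and $1+\frac1q=\frac1{q_0}+\frac1{q_1}$, and with $\bar U=\max(U,U')$,
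\begin{equation}\label{lin}
[\Box^{-1}H]_{q,T,U}\lesssim\sum_{U'\le T'\lesssim T}T^{\frac2q-1}\,T'^{\,3-\frac1{q_1}-\frac2{q_0}}\,U'\,\bar U^{\frac1{q_1}-1}[H]_{q_0,T',U'}.
\end{equation}
The kernel of $\Box^{-1}$ is $\frac1{2\pi}\delta_0((t-t')^2-|x-x'|^2)$ on $t'<t$. Let $(t,x)\in\Omega_{T,U}$ and $(t',x')\in\Omega_{T',U'}$. Put $a=t_--t'_-$, $b=t_+-t'_+$ and $\alpha=|\theta-\theta'|$. The argument of $\delta_0$ equals $ab-rr'\alpha^2$. Where it vanishes we have $a,b\ge0$ and $t_-\le t'_+$; in particular $T'\lesssim T$. Integrating in $t'_+$, we see that the source block contributes at most $\int_{S^2}k\,H^*(\theta')\,d\theta'$, where
\[
k\lesssim\int\frac{r'^2}{a+r\alpha^2}\,dt'_-
\]
and the integral runs over the points of the cone in the source block.

The integrand is $O\bigl(T'^3T^{-1}(a+T'\alpha^2)^{-1}\bigr)$. If $T'\sim T$, this follows from $r'\le r+a/2$ and $r,a\lesssim T$. If $T'\ll T$, then $r\sim b\sim T$, so $r\alpha^2\sim aT/r'$ and $a\sim r'\alpha^2$. The integrand is then $O(r'^3/(aT))$, and $r'/a\lesssim\min(T'/a,\alpha^{-2})$.

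Next, $k=0$ unless $\alpha^2\lesssim\bar U/T'$. Indeed, if $r\gtrsim T$ and $r'\gtrsim T'$, this follows from $\alpha^2=ab/(rr')$ and $a\lesssim\bar U$. Otherwise $\bar U\gtrsim T'$ and there is nothing to prove.

Finally, $a\sim\bar U$ unless $U\sim U'$. Therefore
\[
k\lesssim\frac{T'^3}T\frac{U'}{\bar U}\log\Bigl(2+\frac{\bar U}{T'\alpha^2}\Bigr)\mathbf 1_{\{\alpha^2\lesssim\bar U/T'\}}.
\]
The right side has $L^{q_1}(S^2)$ norm $O\bigl(T'^3T^{-1}U'\bar U^{-1}(\bar U/T')^{1/q_1}\bigr)$. Young's inequality on $S^2$ gives \eqref{lin}.

Take $q_0=1$ and $3\le q=q_1<\infty$. Since $3\sigma<\frac23\le1-\frac1q$, summation gives
\begin{equation}\label{lin2}
[\Box^{-1}H]_{q,T,U}\lesssim T^{\frac1q-3\sigma}U^{\frac1q-1}\sup_{T',U'}T'^{\,3\sigma}U'^{\,3/2}[H]_{1,T',U'}.
\end{equation}
Let $\|g\|_X=\sup T^\sigma U^{1/2}[g]_3$. Because $\frac13-3\sigma\le-\sigma$, the case $q=3$ yields
\[
\|\Box^{-1}(g_1g_2g_3)\|_X\lesssim\|g_1\|_X\|g_2\|_X\|g_3\|_X.
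\]
By \eqref{zsum}, $\|z\|_X\lesssim\delta$. So $y\mapsto-\Box^{-1}(z+y)^3$ is a contraction on the ball of radius $\delta$ in $X$ when $N_0$ is large. Its fixed point satisfies the first bound in \eqref{y} by \eqref{lin2}, and hence \eqref{w} holds.

Now apply \eqref{lin} with $q=\infty$ and $q_0=q_1'$, using $[w^3]_{q_0}\lesssim\delta T^{-3\sigma}U^{-3/2}$. We get $[y]_\infty\lesssim\delta T^{1/q_1-3\sigma}U^{1/q_1-1}$. For large $q_1$ this is the second bound in \eqref{y}.
\end{proof}

\section{Proof of Theorem \ref{thm:fail}}\label{sec:fail}

We place a sequence of wave packets far apart, so that each evolves alone for a long time. We then detect the radiation that each one emits.

\medskip

\noindent{\bf The data.} Fix a Schwartz function $\varphi\ge0$ with $\varphi(0)=1$ whose Fourier transform is supported where $\psi=1$. Let $\delta>0$ be small and let $N_n$ be a rapidly increasing sequence of integers. Set
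\[
T_n=N_n/n,\qquad R_n=N_n^{1/n},\qquad a_n=(\delta/T_n)^{1/(2\rho)}.
\]
Take $f_2=0$ and
\[
f_1=\sum_na_n\varphi(x-R_ne_1)\bigl(\cos N_n(x_1-R_n)+\cos2N_n(x_1-R_n)\bigr).
\]
The $n$-th term has norm $O(R_n^mN_n^sa_n)$ in $\cH^{s,m}$. This is summable for all $m$ and all $s<\frac1{2\rho}$. The randomization replaces the bracket by $2p_n(N_n(x_1-R_n))$, where
\[
p_n(\vartheta)=\tfrac12\operatorname{Re}\bigl(h_{N_ne_1}e^{i\vartheta}+h_{2N_ne_1}e^{2i\vartheta}\bigr).
\]
Let $\mathfrak m_n$ be the mean of $F(p_n)$ over a period. The mean of $F(\cos\vartheta+\lambda\cos2\vartheta)$ is positive for small $\lambda>0$. Indeed, it vanishes at $\lambda=0$, where its derivative is the mean of $\rho|\cos\vartheta|^{\rho-1}\cos2\vartheta$, and this is positive. So there is $c_0>0$ such that the events
\[
\{|h_{N_ne_1}|+|h_{2N_ne_1}|\le10,\ \ \mathfrak m_n\ge c_0\}
\]
have a fixed positive probability. They are independent, so almost surely infinitely many of them occur. We consider such an $n$, large, and drop it from the notation.

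Write $\ell=x_1-t-R$ and $y=(x_2,x_3)$. The region
\[
D=\{0\le t\le T,\ \ \ell\ge-1,\ \ |x-Re_1|\le3T-t\}
\]
contains the backward light cone of each of its points. Almost surely the coefficients of the $j$-th packet are $O(j)$. For $j\ne n$, this packet is a Schwartz function centered at distance $\gtrsim R_{\max(j,n)}$ from the base of $D$. By Kirchhoff's formula, if the $N_j$ grow fast enough, these packets together contribute $O_\omega(N^{-10})$ to $z=u_f^\omega$ on $D$.

The $n$-th packet splits into two, moving in the directions $\pm e_1$. The second leaves $D$ at once. For the first we expand the phase as in Lemma~\ref{lem:packet}, using $t/N\le1/n$. On $D$ this gives
\begin{equation}\label{zD}
z=a\,\varphi(\ell,y)\,p(N\ell)+O\bigl(a(n^{-1}+\jb t^{-2})\jb\ell^{-2}\jb y^{-3}\bigr).
\end{equation}

\medskip

\noindent{\bf The solution on $D$.} Let $\|g\|_{Y^q}=\bigl\|\sup_{t,\ell}\jb\ell^2|g|\mathbf 1_D\bigr\|_{L^q(dy)}$. Suppose that $|H|\le\jb\ell^{-4}h(y)$ on $D$. In the variables $d=(t-t')-(x_1-x_1')$ and $\bar d=(t-t')+(x_1-x_1')$, the kernel of $\Box^{-1}$ is a multiple of $\delta_0(d\bar d-|y-y'|^2)$. Here $d\ge0$, $0\le\bar d\le2T$ and $\ell'=\ell+d$. Integrating in $\bar d$ gives, on $D$,
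\[
|\Box^{-1}H|\lesssim\jb\ell^{-2}(k*h)(y),\qquad k(y)=\int_{|y|^2/2T}^\infty\jb\lambda^{-2}\frac{d\lambda}\lambda.
\]
By scaling, $\|k\|_{L^q(\bR^2)}\lesssim T^{1/q}$ for $1\le q<\infty$. Hence
\begin{equation}\label{Y}
\|\Box^{-1}(F(g)-F(\tilde g))\|_{Y^q}\lesssim T^{1/q}\|g-\tilde g\|_{Y^\rho}\bigl(\|g\|_{Y^\rho}+\|\tilde g\|_{Y^\rho}\bigr)^{\rho-1}.
\end{equation}
By \eqref{zD}, $\|z\|_{Y^\rho}\lesssim a$. Also $Ta^{\rho(\rho-1)}\le Ta^{2\rho}=\delta$, since $\rho\ge3$. So for small $\delta$ the map $v\mapsto-\Box^{-1}F(z+v)$ has a fixed point on $D$, with
\begin{equation}\label{vD}
\|v\|_{Y^\rho}\lesssim\delta^{1/\rho}a,\qquad\|v\|_{Y^1}\lesssim Ta^\rho.
\end{equation}
By \eqref{Y} with $q=2\rho$, the fixed point lies in $L^\rho_tL^{2\rho}_x(D)$. The Strichartz estimates on short intervals and finite speed of propagation give uniqueness in this class. So if $u$ is global, then $v=u-z$ on $D$.

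\medskip

\noindent{\bf The radiation.} Let $0\le\zeta\in C_c^\infty((-1,1))$ with $\zeta(0)>0$, and let $\chi\in C_c^\infty(\bR^2)$ equal $1$ near $0$. For a large constant $\Lambda$ put $W=\Lambda T^{1/2}$ and $\Phi=\zeta(\ell)\chi(y/W)$. For $0\le t\le T$ the support of $\Phi$ lies in $D$, and $|\Box\Phi|\lesssim W^{-2}\zeta(\ell)$. With $\mathcal B(v)=\int(v_t\Phi-v\Phi_t)\,dx\big|_{t=T}$ we have
\[
-\mathcal B(v)=\int_0^T\!\!\int F(z)\Phi+\int_0^T\!\!\int(F(z+v)-F(z))\Phi+\int_0^T\!\!\int v\,\Box\Phi.
\]
By \eqref{zD}, the homogeneity of $F$ and averaging over the fast variable $N\ell$, the first term equals
\[
Ta^\rho\Bigl(\mathfrak m\int\varphi^\rho\zeta\,d\ell\,dy+o(1)\Bigr)\qquad\text{as }n\to\infty.
\]
By \eqref{vD}, the other two terms are $O(\delta^{1/\rho}Ta^\rho)$ and $O(\Lambda^{-2}Ta^\rho)$. We fix $\delta$ small and $\Lambda$ large. Since $Ta^\rho=(\delta T)^{1/2}$, there is $c>0$ such that, for infinitely many $n$,
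\begin{equation}\label{lower}
|\mathcal B(v)|\ge cW.
\end{equation}

Suppose now that $\|\vec u(t)-\vec u_+(t)\|_{\cH^0}\to0$ for a free wave $u_+$ with data in $\cH^0$. Since $\|\vec\Phi(T)\|_{\cH^1}\lesssim W$, we get $\mathcal B(v)=\mathcal B(u_+-z)+o(W)$. Let $\widetilde\Phi$ be the free wave with the data of $\Phi$ at time $T$. Then $\mathcal B(u_+-z)$ equals the same pairing of $u_+-z$ with $\widetilde\Phi$ at time $0$.

Because $\Phi_t=-\partial_1\Phi$, the data of $\widetilde\Phi$ are $O(W)$ in both $\dot H^1\times L^2$ and $L^2\times\dot H^{-1}$. So at time $0$ they are $O(W)$ in $\cH^1$. They are also supported in $x_1\ge R_n-1$, and $R_n\to\infty$. After division by $W$ they therefore tend weakly to zero in $\cH^1$. Since $u_+-z$ has fixed data in $\cH^0$, we conclude that $\mathcal B(u_+-z)=o(W)$. This contradicts \eqref{lower} and completes the proof of Theorem~\ref{thm:fail}.\qed

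\end{document}
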